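\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{ex}[prop]{Example}
\newtheorem{rem}[prop]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title{Contact spheres on $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A contact sphere on a $3$-manifold is a triple of $1$-forms all of whose
non-trivial linear combinations are contact forms. We prove that every
closed, oriented $3$-manifold carries a contact sphere, and that the induced
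spin structure can be prescribed. More generally, a contact sphere
defined near a closed subset extends over the manifold as soon as it
extends as a coframe. The proof rests on a method for performing Dehn
surgery on contact spheres along arbitrary knots.
\end{abstract}

\maketitle

\section{Introduction}
Every closed, orientable $3$-manifold is parallelisable, and by a theorem of
Martinet~\cite{mart71} it admits a contact form. Gonzalo~\cite{gonz87}
showed that it can even be parallelised by three contact forms.
A \emph{contact sphere}, in the sense of Geiges and
Gonzalo~\cite{gego95}, is a much stronger structure: a triple of $1$-forms
such that \emph{every} non-trivial linear combination with constant
coefficients is a contact form. A pair with this property is called a
\emph{contact circle}.

These structures are closely tied to Seifert fibrations. The basic example
lives on $S^3$, where the dual vector fields generate a $2$-sphere of Hopf
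fibrations. The study of contact circles on quotients
of~$S^3$ in~\cite{gego16} was one of the motives for the classification of
the Seifert fibrations of lens spaces by Geiges and Lange~\cite{gela18}.

The existence problem for contact circles was solved in~\cite{gego97}:
they exist on all closed, orientable $3$-manifolds. Contact spheres were found
in \cite{gego95,gego97} on
\begin{enumerate}
\item[(i)] the quotients of $\SU(2)$ by its finite subgroups,
\item[(ii)] $S^1\times S^2$, and
\item[(iii)] connected sums of these manifolds.
\end{enumerate}
To our knowledge, no other closed $3$-manifold has since been shown to carry one.
The list contains no aspherical manifold, and among lens spaces it
already misses $L(5,2)$. The known results on contact spheres with
additional structure are restrictive. Taut contact spheres exist only on
the manifolds in~(i), see~\cite{gego95}, and Zessin~\cite{zess05} showed that a
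principal circle bundle over an orientable surface can carry an invariant
contact sphere only if that surface is~$S^2$.

In this paper we solve the existence problem for contact spheres.
Corollary~\ref{cor:existence} says that \emph{every closed, oriented
$3$-manifold carries a contact sphere, inducing any given spin structure}.
This is a special case of Theorem~\ref{thm:extension}: \emph{a contact sphere
given near a closed subset extends over the manifold if and only if it
extends as a coframe}. On the way we show in Theorem~\ref{thm:surgery}
that Dehn surgery on contact spheres is possible along every knot.

Once the spin structure is fixed, the homotopy class of a coframe is
determined by a single integer. Proposition~\ref{prop:degree} shows that a
half-line of these integers is realised by contact spheres. We do not
know whether all of them are.

Section~\ref{section:operations} provides two local operations, the connected
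sum and a surgery along closed orbits of the dual vector fields.
The main difficulty is that a given knot need not be isotopic to such an orbit.
In Section~\ref{section:knots} we overcome this by approximating the knot by
a polygon and letting an orbit jump along the edges through $1$-handles,
which are then cancelled by surgery along the edges themselves.
In Section~\ref{section:extension} we use these surgeries to fill the holes left by
Gromov's $h$-principle for open manifolds.

Apart from this $h$-principle, we need only standard facts from
$3$-dimensional and contact topology. For the latter we refer
to~\cite{geig08}.

\section{Contact spheres}
\subsection{Definitions}
All $3$-manifolds are oriented, and everything is smooth.
Given a triple $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ of $1$-forms on~$M$
and $\lambda\in\R^3$, we write $\alpha_\lambda=\sum\lambda_i\alpha_i$. We call
$\alpha$ a \emph{contact sphere} if
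\begin{equation}
\label{eqn:sphere}
\alpha_\lambda\wedge\rmd\alpha_\lambda>0\;\;\;\text{for all $\lambda\neq 0$}.
\end{equation}
Then $\alpha$ is a coframe. Since $-\alpha$ also
satisfies~(\ref{eqn:sphere}), we may and shall require all our coframes to
satisfy $\alpha_1\wedge\alpha_2\wedge\alpha_3>0$. An \emph{isomorphism} of
contact spheres is a diffeomorphism pulling back one triple to the other.
We can \emph{rotate} a contact sphere by applying a constant matrix in
$\SO(3)$ to the triple.

Let $X_\lambda$ be the vector field with $\alpha(X_\lambda)=\lambda$.
An orbit segment of $X_\lambda$, $|\lambda|=1$, is called a
\emph{straight arc} of \emph{direction}~$\lambda$, and a closed orbit is
called an \emph{axis}. The map sending $x\in\R^3$ to the time-$1$ image of
$p\in M$ under the flow of $X_x$ is a local diffeomorphism at~$0$.
In the resulting \emph{normal coordinates}, the straight arcs through $p$
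are the lines through the origin, and $\alpha$ takes the value $x$ on the
radial vector field $\sum x_i\partial_{x_i}$.

An axis $K$ of direction $\lambda$ is transverse to the contact
structure $\ker\alpha_\lambda$, and this plane field has the nowhere
zero section $X_\mu$, where $0\neq\mu\perp\lambda$. We call the framing of
$K$ given by $X_\mu$ the \emph{natural framing}. If $K$ lies in a ball or
in~$S^3$, this framing corresponds to the self-linking number $\slk(K)$ of the
transverse knot~$K$. This number is congruent modulo~$2$
to the Euler characteristic of a
Seifert surface, see \cite[Section~4.6]{geig08}, so it is odd.

\subsection{Two models}
\label{subsection:models}
On $\R^3$ consider the triple
\[ \omega=\rmd x+x\times\rmd x.\]
Here $\omega_\lambda\wedge\rmd\omega_\lambda=2|\lambda|^2\,
\rmd x_1\wedge\rmd x_2\wedge\rmd x_3$, so $\omega$ is a contact sphere.
The coordinates $x$ are normal coordinates for~$\omega$.

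The \emph{standard} contact sphere on $S^3\subset\Hp=\C^2$ is the
coframe with $X_\lambda(q)=\lambda q$ for
$\lambda\in\mathrm{Im}\,\Hp$. Explicitly,
\[ \alpha_1=\mathrm{Im}(\overline{z}_1\,\rmd z_1+\overline{z}_2\,\rmd z_2),
\;\;\;\alpha_2+\rmi\alpha_3=z_1\,\rmd z_2-z_2\,\rmd z_1.\]
Every great circle is an axis. It is a Hopf fibre transverse to a
standard contact structure, so its self-linking number is~$-1$.

\subsection{Patching}
The next lemma is an instance of Gromov's local flexibility of open
differential relations, cf.~\cite{baha22}.

\begin{lem}
\label{lem:patch}
Let $\alpha$ be a contact sphere on~$M$, and $K\subset M$ a point or a knot.
Let $\alpha'$ be a contact sphere defined near $K$ that coincides with
$\alpha$ on $TM|_K$. Then there is a contact sphere on $M$ that equals
$\alpha'$ near~$K$, and $\alpha$ outside any given neighbourhood of~$K$.
\end{lem}

\begin{proof}
Let $r$ be the distance from~$K$, and set
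$\gamma=\alpha+\chi(r)(\alpha'-\alpha)$ with $0\leq\chi\leq1$. Then
\[ \gamma_\lambda\wedge\rmd\gamma_\lambda=
\gamma_\lambda\wedge\bigl((1-\chi)\,\rmd\alpha_\lambda+
\chi\,\rmd\alpha'_\lambda\bigr)+
\chi'\,\gamma_\lambda\wedge\rmd r\wedge(\alpha_\lambda'-\alpha_\lambda).\]
Let $|\lambda|=1$. Along $K$, the first summand is a convex combination of
two positive forms. Hence, relative to a fixed volume form, it is at least
some $c>0$ on a small neighbourhood $\{r\leq r_0\}$, whatever the value
of~$\chi$. The second summand is bounded in absolute value
by $Cr|\chi'|$, with $C$
independent of~$\chi$. Since $\int_0^{r_0}\rmd r/r=\infty$, we can choose
$\chi$ equal to $1$ near~$0$, equal to $0$ near~$r_0$, and with
$r|\chi'|<c/C$.
\end{proof}

\begin{cor}
\label{cor:local}
Let $\alpha$ be a contact sphere on~$M$. Every point of $M$ has a
neighbourhood that embeds isomorphically into $S^3$, equipped with a suitable
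contact sphere.
\end{cor}

\begin{proof}
Use normal coordinates to transplant the germ of $\alpha$ to a point of the
standard~$S^3$, and apply the lemma.
\end{proof}

\subsection{Open manifolds}
Condition (\ref{eqn:sphere}) is an open differential relation, invariant
under orientation-preserving diffeomorphisms. The $1$-jets that satisfy it and
lie over a given coframe at a point form a non-empty convex set. So the space
of formal solutions is homotopy equivalent to the space of coframes, and
Gromov's $h$-principle \cite[Section~7.2]{elmi02} takes the following form.

\begin{thm}[Gromov]
\label{thm:gromov}
Let $W$ be an open $3$-manifold.

(i) Let $A\subset W$ be a compact, possibly empty, codimension zero submanifold
such that no component of $W\setminus A$ is relatively compact.
A coframe on $W$ that is a contact sphere near $A$ is homotopic, relative to a
neighbourhood of~$A$, to a contact sphere.

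(ii) Two contact spheres on $W$ that are homotopic as coframes are joined by a
smooth path of contact spheres.
\end{thm}

\section{Two local operations}
\label{section:operations}
\subsection{Connected sums}
Connected sums of contact spheres appear in~\cite{gego97}. We need a
version that keeps track of all straight arcs at once. By
\emph{attaching a handle} at two distinct points $p,q\in M$ we mean
removing small balls around $p$ and $q$, and joining the boundary spheres by
a \emph{neck} $[-\varepsilon,\varepsilon]\times S^2$, compatibly with the
orientations. Here $M$ may be disconnected.

\begin{lem}
\label{lem:handle}
Let $\alpha$ be a contact sphere on~$M$. The manifold obtained by attaching a
handle at $p,q$ carries a contact sphere with the following properties.

(i) It equals $\alpha$ outside any given neighbourhood of $\{p,q\}$.

(ii) For each unit vector $u$, the straight arc arriving at $p$ in direction
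$u$ continues through the neck along
$[-\varepsilon,\varepsilon]\times\{u\}$, and then along the straight arc leaving
$q$ in direction~$u$.

(iii) Suppose that $p$ lies on an axis $K$ contained in a ball, and $q$ on an axis
$K'$ of the same direction in another component, diffeomorphic to~$S^3$. Then
$K\#K'$ is an axis, and $\slk(K\#K')=\slk(K)+\slk(K')+1$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:patch} we may assume that $\alpha=\omega$ on
$\{|x|\leq2\varepsilon\}$, in normal coordinates about either point. The
interpolation in that lemma does not change the value of $\alpha$ on the radial
vector field, so it preserves the straight arcs through $p$ and~$q$.

On $\R\times S^2$, with coordinates $(t,u)$, consider the triple
\[ \gamma=u\,\rmd t+c(t)\,\rmd u+b(t)\,u\times\rmd u.\]
For a unit vector $\lambda$, let $\zeta=\langle\lambda,u\rangle$, and let $\phi$
be the angle about~$\lambda$. Then
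$\gamma_\lambda=\zeta\,\rmd t+c\,\rmd\zeta+b(1-\zeta^2)\,\rmd\phi$, and
\[ \gamma_\lambda\wedge\rmd\gamma_\lambda=
\bigl(2b\zeta^2+(1-\zeta^2)(b+cb'-bc')\bigr)\,\rmd t\wedge\sigma,\]
where $\sigma=\rmd\phi\wedge\rmd\zeta$ is the area form of~$S^2$. Thus $\gamma$
is a contact sphere if
\begin{equation}
\label{eqn:neck}
b>0\;\;\;\text{and}\;\;\;(c/b)'<1/b.
\end{equation}
Choose $b>0$ with $b=t^2$ for $|t|\geq\varepsilon$ and
$\int_{-\varepsilon}^{\varepsilon}\rmd t/b>2/\varepsilon$. This inequality
allows us to choose $c$ subject to (\ref{eqn:neck}) and with $c/b=1/t$ for
$|t|\geq\varepsilon$. On each of the two regions $\pm t\geq\varepsilon$,
the map $x=tu$ preserves orientation and pulls back $\omega$ to~$\gamma$. We use
it to glue the side $t<0$ to the chart about~$p$, and the side $t>0$ to
the chart about~$q$. This proves~(i), and (ii) follows from
$\gamma(\partial_t)=u$.

In (iii), let $\lambda$ be the common direction. The new axis crosses the
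neck along the two lines $u=\pm\lambda$. Choose Seifert surfaces for $K$ and
$K'$ that meet the removed balls in flat half-discs corresponding to the same
half great circle in~$S^2$, and join them by a product band in the neck. Along
the removed diameters, the twisting of the natural framing against these
surfaces tends to $0$ with~$\varepsilon$. Identify $T_uS^2$ with~$\C$,
with $\rmi$ acting as $u\times\cdot$. Along either of the two lines,
the natural framing is $(c+\rmi b)^{-1}\mu$. As $t$ crosses the neck, the argument
of $c+\rmi b$ goes from almost $\pi$ to almost~$0$ within $(0,\pi)$.
So each line contributes a right-handed half twist.
\end{proof}

\subsection{Surgery along an axis}
For the one contact structure $\ker\alpha_3$, the following construction is a
transverse surgery of the kind that goes back to Martinet~\cite{mart71}.
The point is that the other two forms can be carried along.

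\begin{lem}
\label{lem:axis-surgery}
Let $K$ be an axis of a contact sphere $\alpha$ on~$M$, with
positive meridian $m$ and with longitude $\ell$ given by the natural framing.
For every integer $k\geq1$, the Dehn surgery along $K$ with new meridian $m+k\ell$
yields a manifold with a contact sphere that equals $\alpha$ outside any given
neighbourhood of~$K$.
\end{lem}

\begin{proof}
After a rotation, to be undone at the end, the direction of $K$ is
$e_3=(0,0,1)$. Let $L$ be its period. Choose tubular coordinates
$(z=r\rme^{\rmi\theta},\varphi)\in\C\times\R/L\Z$ such that
$\alpha_1+\rmi\alpha_2=\rmd z$ and $\alpha_3=\rmd\varphi$ on $TM|_K$.
Then $m$ is the $\theta$-circle, and $\ell$ the $\varphi$-circle.

Fix $0<\kappa<2\pi/kL$. For a function $u(r)\geq -kL/2\pi$, set
$v=1+\kappa u>0$, and define a triple $\gamma^u$ on $\{r>0\}$ by
\[ \gamma_1+\rmi\gamma_2=\rme^{\rmi\theta}(\beta_1+\rmi\beta_2),\;\;\;
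\gamma_3=\rmd\varphi+u\,\rmd\theta,\]
where $\beta_1=v^2\,\rmd r$ and $\beta_2=rv\,(\rmd\theta-\kappa\,\rmd\varphi)$.
Then $\rmd\gamma_3=u'\,\rmd r\wedge\rmd\theta$, and
$\rmd(\gamma_1+\rmi\gamma_2)=\rme^{\rmi\theta}(B_1+\rmi B_2)$ with
\[ B_1=\kappa rv\,\rmd\theta\wedge\rmd\varphi,\;\;\;
B_2=(rv)'\,\rmd r\wedge(\rmd\theta-\kappa\,\rmd\varphi)
-v^2\,\rmd r\wedge\rmd\theta.\]
As multiples of $\rmd r\wedge\rmd\theta\wedge\rmd\varphi$, we find
\[ \beta_1\wedge B_1=\beta_2\wedge B_2=\kappa rv^3,\;\;\;
\gamma_3\wedge\rmd\gamma_3=u',\;\;\;
\gamma_3\wedge B_2=-\beta_2\wedge\rmd\gamma_3=\kappa rvu',\]
and the other four products vanish. Therefore
\begin{equation}
\label{eqn:tube}
\gamma_\lambda\wedge\rmd\gamma_\lambda=
\Bigl(\kappa v^3(\lambda_1^2+\lambda_2^2)+\frac{u'}{r}\lambda_3^2\Bigr)\,
r\,\rmd r\wedge\rmd\theta\wedge\rmd\varphi.
\end{equation}
So $\gamma^u$ is a contact sphere whenever $u'>0$.

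Suppose that $u=u_0+r^2$ near $r=0$, where $u_0\in\{0,-kL/2\pi\}$.
Then $\psi=\varphi+u_0\theta$ is well defined in $\R/L\Z$, and near $r=0$ we have
\[ \gamma_1+\rmi\gamma_2=v\bigl((1+\kappa u_0)\,\rmd z+
\kappa z\,(r\,\rmd r-\rmi\,\rmd\psi)\bigr),\;\;\;
\gamma_3=\rmd\psi+r^2\,\rmd\theta.\]
These forms extend smoothly over the core of the solid torus with
coordinates $(z,\psi)$. By~(\ref{eqn:tube}), the extension is a contact sphere.

For $u=r^2$ this extension coincides with $\alpha$ on $TM|_K$. By
Lemma~\ref{lem:patch} we may assume that it equals $\alpha$ on some tube
$\{r\leq\delta\}$. Now replace $u$ by a function with $u'>0$ on $(0,\delta]$
that equals $r^2$ near $\delta$ and $-kL/2\pi+r^2$ near~$0$. The meridian
$\{\psi=\text{const.}\}$ of the new solid torus is $m+k\ell$.
\end{proof}

For $k=1$ the surgery is integral. If $K$ lies in a ball or in~$S^3$, its
coefficient is $\slk(K)+1$.

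\begin{ex}
\label{ex:lens}
Along a great circle in the standard $S^3$, the surgery coefficient is
$-1+1/k$. For $k=1$ we obtain $S^1\times S^2$, and for $k\geq2$ the lens space
$L(k-1,1)$. In particular, $k=2$ gives a new contact sphere on~$S^3$.
\end{ex}

\begin{lem}
\label{lem:unknots}
There is a contact sphere on $S^3$ that has unknotted axes of self-linking
numbers $-3$ and~$1$.
\end{lem}

\begin{proof}
In the standard $S^3$, apply Lemma~\ref{lem:axis-surgery} with $k=1$ to the great
circles $\{z_1=0\}$ and $\{z_2=0\}$. These two $0$-surgeries interchange the
meridians of the two solid tori bounded by $T=\{|z_1|=|z_2|\}$. The
identity of $T$ therefore extends to a diffeomorphism from the new manifold
to~$S^3$ that interchanges the two sides of~$T$, and so reverses orientation.

The great circles $K_\pm=\{(\rme^{\rmi s},\rme^{\pm\rmi s})/\sqrt{2}\}\subset T$
are thus unknotted axes in the new $3$-sphere. The framing of $K_\pm$ given by $T$
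corresponds to $\pm1$ before the surgeries and to $\mp1$ afterwards. Its
difference from the natural framing is unchanged, so now
$\slk(K_\pm)=-1\mp2$.
\end{proof}

\section{Surgery along arbitrary knots}
\label{section:knots}
\subsection{Turning a knot into an axis}

\begin{prop}
\label{prop:axis}
Let $\alpha$ be a contact sphere on~$M$, and $K\subset M$ a knot with
tubular neighbourhood~$V$. There is a contact sphere on~$M$, equal to
$\alpha$ outside~$V$, for which $K$ is an axis.
\end{prop}

\begin{proof}
Any two nearby points are joined by a unique short straight arc.
Joining the successive points of a fine subdivision of~$K$, we obtain an
embedded polygon with straight edges that is isotopic to $K$ in $\Int V$. After
moving the vertices slightly, we may assume that at each vertex the
directions of the two edges and $e_3$ are linearly independent.

Write $q_1,\ldots,q_n$ for the vertices, indexed cyclically. Let $A_i$ be a very
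short straight arc of direction~$e_3$, from $q_i$ to a point~$p_i$. Let $J_i$
be the short straight arc from $p_i$ to~$q_{i+1}$; its direction $\nu_i$ differs from
$\pm e_3$. By the linear independence, the polygon
\[ P=A_1\cup J_1\cup\ldots\cup A_n\cup J_n\]
is again embedded, and isotopic to $K$ in $\Int V$.

For each $i$, attach a handle at $p_i,q_{i+1}$ as in Lemma~\ref{lem:handle},
using very small balls. The arc $A_i$ now continues as~$A_{i+1}$, crossing the
$i$th neck along the line $u=e_3$. So the $A_i$ join up to a single axis~$K'$.
The reverse of $J_i$ leaves $q_{i+1}$ and arrives at $p_i$ in direction
$-\nu_i$, so it closes up to an axis~$J_i'$, which crosses the $i$th neck once,
along the line $u=-\nu_i$. The axes $K',J_1',\ldots,J_n'$ are pairwise disjoint.
Apply Lemma~\ref{lem:axis-surgery} with $k=1$ inside a thin tube $N_i$ around
each~$J_i'$. This gives a manifold $M'$ with a contact sphere, for which $K'$ is
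still an axis.

It remains to identify the pair $(M',K')$. Let $B_i\subset M$ be the union of the
two balls removed at $p_i,q_{i+1}$ and the part of $N_i$ outside the neck. This is a
ball meeting $P$ in an unknotted arc. In $M'$ it has been replaced by the union
$B_i'$ of two pieces: the solid torus that replaces~$N_i$, and the complement
$[-\varepsilon,\varepsilon]\times D^2$ of $N_i$ in the neck. The second piece is
attached to the first as a $2$-handle, along a meridian of~$J_i'$. Since the
surgery is integral, this curve is a longitude of the new solid torus. So $B_i'$
is a ball. Moreover, $K'\cap B_i'$ is a cocore of the $2$-handle. Its exterior in
$B_i'$ is a solid torus, so it is an unknotted arc.

The identification $\partial B_i'=\partial B_i$ therefore extends to the
balls so as to match the arcs, up to smoothing corners. We obtain a diffeomorphism
$(M',K')\rightarrow(M,K)$ that is the identity outside~$V$, and we use it to
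transfer the contact sphere to~$M$.
\end{proof}

\subsection{The surgery theorem}

\begin{thm}
\label{thm:surgery}
Let $\alpha$ be a contact sphere on~$M$, and $K\subset M$ a knot with
tubular neighbourhood~$V$.

(i) Some integral surgery along $K$ yields a manifold with a contact sphere that
equals $\alpha$ outside~$V$.

(ii) If $K$ lies in a ball, the coefficient of this surgery can be any
prescribed even integer.
\end{thm}

\begin{proof}
Part (i) follows from Proposition~\ref{prop:axis} and
Lemma~\ref{lem:axis-surgery}.

For (ii) we may assume that $V$ lies in the ball, and that $K$ is an axis. Let
$K'\subset S^3$ be one of the two axes from Lemma~\ref{lem:unknots}, with the contact
sphere on $S^3$ rotated so that $K'$ has the same direction as~$K$. The connected sum with
$(S^3,K')$ does not change the pair $(V,K)$, up to a diffeomorphism fixed near
$\partial V$. By Lemma~\ref{lem:handle}~(iii), it changes $\slk(K)$ by $-2$
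or~$2$, respectively. Since $\slk(K)$ is odd, we can in this way give
the surgery coefficient $\slk(K)+1$ any even value.
\end{proof}

\begin{rem}
By a theorem of Kaplan~\cite{kapl79}, every closed, oriented $3$-manifold is
obtained from $S^3$ by surgery along a link with even coefficients. So
Theorem~\ref{thm:surgery} already settles the existence problem, without
recourse to Theorem~\ref{thm:gromov}.
\end{rem}

\section{The extension theorem}
\label{section:extension}
We now come to the main result.

\begin{thm}
\label{thm:extension}
Let $M$ be a closed, oriented $3$-manifold, $A\subset M$ a closed subset, and
$\alpha$ a coframe on $M$ that is a contact sphere near~$A$. Then there is a
contact sphere on $M$ that equals $\alpha$ near~$A$. It can be chosen homotopic to
$\alpha$, relative to~$A$, on the complement of finitely many disjoint balls in
$M\setminus A$.
\end{thm}

Every spin structure on $M$ is induced by a coframe, and the induced spin structure
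depends only on the homotopy class of the coframe over the $2$-skeleton. So the case
$A=\emptyset$ gives the following.

\begin{cor}
\label{cor:existence}
Every closed, oriented $3$-manifold carries a contact sphere. Each of its spin
structures is induced by a contact sphere.
\qed
\end{cor}

\subsection{Germs along spheres}
By a \emph{germ} we mean the isomorphism class of a germ of a contact sphere
along a cooriented $2$-sphere. We write $G\prec G'$ if there is a contact sphere
on a neighbourhood of $[0,1]\times S^2$ in $\R\times S^2$ whose germs along
$\{0\}\times S^2$ and $\{1\}\times S^2$, cooriented by~$\partial_t$, are $G$
and~$G'$, respectively. This relation is transitive. We shall show that it holds
for all pairs of germs.

For a contact sphere $\alpha$ on $\R\times S^2$ and a function
$h\colon S^2\rightarrow\R$, let $G(\alpha,h)$ be the germ of $\alpha$ along the
graph $\{t=h\}$. Trivially, $G(\alpha,0)\prec G(\alpha,1)$. The essential step is
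to go backwards. The idea is that instead of moving a surface backwards across a
small ball, one moves it forwards across the complement of that ball in~$S^3$.
This resembles the bubbling of branched projective structures
in~\cite{gkm00}. Here a surgery takes the place of the branching.

\begin{lem}
\label{lem:back}
For every contact sphere $\alpha$ on $\R\times S^2$ we have
$G(\alpha,1)\prec G(\alpha,0)$.
\end{lem}

\begin{proof}
\textbf{Step 1.} We split the motion into small pieces. Cover $[-1,2]\times S^2$
by open sets as in Corollary~\ref{cor:local}. Take a partition of unity
$\rho_1,\ldots,\rho_n$ on~$S^2$, with $\rho_j$ supported in the interior of a
small closed disc~$\Delta_j$, and read these indices modulo~$n$. For a large
integer~$N$, set $\delta=1/N$ and
\[ h_0=1,\;\;\; h_j=h_{j-1}+\delta/n-2\delta\rho_j,\;\;\;j=1,\ldots,nN.\]
Then $h_{nk}=1-k\delta$, and $|h_j-h_{nk}|\leq2\delta$ for $nk\leq j\leq n(k+1)$.
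In particular, $h_{nN}=0$. By transitivity, it suffices to prove
$G(\alpha,h)\prec G(\alpha,h')$ for $h=h_{j-1}$ and $h'=h_j$.

Write $\Delta=\Delta_j$. We have $h'=h+\delta/n$ outside $\Int\Delta$. There is an
interval $I$ of length $6\delta$ that contains the values of $h$, $h'$
and $g:=h+\delta/2n$. If the discs and $\delta$ are small enough, then
$I\times\Delta$ lies in one set $U$ of our cover. Fix an isomorphic embedding of
$U$ into~$S^3$.

\vspace{1mm}

\textbf{Step 2.} We construct a new manifold. Let $D\subset U$ be the graph of $g$
over~$\Delta$. Its boundary lies in the open set $U\cap\{h<t<h'\}$. Choose a thin
tubular neighbourhood $V$ of $\partial D$ in this open set, meeting $D$ in a
collar. By Theorem~\ref{thm:surgery}~(ii), we can perform $0$-surgery along the
unknot $\partial D$, changing the contact sphere only in~$V$. We make the
identical change in the copy of $V$ in~$S^3$. This gives contact spheres on
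\[ W\cong(\R\times S^2)\,\#\,(S^1\times S^2)\;\;\;\text{and}\;\;\;
Y\cong S^1\times S^2.\]
The disc $D\setminus V$ and a meridional disc of the new solid torus form a
sphere~$\Sigma$. It lies in both $W$ and~$Y$, with isomorphic neighbourhoods.
We distinguish its upper and lower side by the coorientation $\partial_t$ of~$D$.

Cut both manifolds open along~$\Sigma$. Glue the lower side in $W$ to the upper
side in~$Y$, and the lower side in $Y$ to the upper side in~$W$. The resulting
manifold $W'$ carries a contact sphere. Since $Y$ cut along $\Sigma$ is
$[0,1]\times S^2$, the manifold $W'$ is diffeomorphic to~$W$.

\vspace{1mm}

\textbf{Step 3.} We embed the two half-cylinders
\[ P_-=\{t\leq h\}\;\;\;\text{and}\;\;\; P_+=\{t\geq h'\}\]
disjointly into~$W'$. The set $P_-$ misses $D$ and~$V$, so it is
naturally a subset of~$W'$. The set $P_+$ misses~$V$, but it may cross~$D$. Its
part below~$D$,
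\[ Z=\{(t,x):x\in\Delta,\;h'(x)\leq t\leq g(x)\},\]
is a compact subset of $I\times\Int\Delta$. We send $Z$ to its copy in~$Y$, and
$P_+\setminus Z$ to its copy in~$W$. The two pieces meet only along~$D$, where the
first lies on the lower side of $\Sigma$ in~$Y$, and the second on the upper side
of $\Sigma$ in~$W$. These sides have been glued. So we have defined an embedding
$P_+\rightarrow W'$ that respects the contact spheres. The same rule extends it to
$\{t>h'-\varepsilon\}$ for small $\varepsilon>0$. Since $P_-\cap P_+\subset Z$, the
images of $P_-$ and $P_+$ in $W'$ are disjoint.

\vspace{1mm}

\textbf{Step 4.} We correct the topology. The images of $P_\pm$ are closed collars
of the two ends of~$W'$. Between them lies a compact manifold~$C$, with boundary
germs $G(\alpha,h)$ and $G(\alpha,h')$. Capping off $C$ with two balls gives the end
compactification of~$W'$, which is $S^1\times S^2$. Choose a knot in $\Int C$ that
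is isotopic in $S^1\times S^2$ to $S^1\times\{*\}$. Every integral surgery along
this knot turns $S^1\times S^2$ into~$S^3$, and hence $C$ into $[0,1]\times S^2$.
By Theorem~\ref{thm:surgery}~(i), one such surgery is compatible with the contact
sphere and leaves the boundary germs unchanged. Thus
$G(\alpha,h)\prec G(\alpha,h')$.
\end{proof}

\begin{prop}
\label{prop:germs}
Any two germs $G,G'$ satisfy $G\prec G'$.
\end{prop}

\begin{proof}
Identifying small tubular neighbourhoods with $\R\times S^2$, we may write
$G=G(\alpha^0,0)$ and $G'=G(\alpha^1,0)$. Since $\pi_2(\SO(3))=0$, the coframes
$\alpha^0$ and $\alpha^1$ are homotopic. By Theorem~\ref{thm:gromov}~(ii), they are
joined by a path $\alpha^s$, $s\in[0,1]$, of contact spheres on $\R\times S^2$.

Fix a function $\chi(t)$ equal to $0$ near $t=0$ and to $1$ near $t=1$. As
(\ref{eqn:sphere}) is a $C^1$-open condition, there is an $\eta>0$ such that
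$\alpha^s+\chi(\alpha^{s'}-\alpha^s)$ is a contact sphere near $[0,1]\times S^2$
whenever $|s-s'|<\eta$. With Lemma~\ref{lem:back} this gives
\[ G(\alpha^s,0)\prec G(\alpha^{s'},1)\prec G(\alpha^{s'},0).\]
Finitely many such steps lead from $G$ to~$G'$.
\end{proof}

\subsection{Filling the holes}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
Enlarge $A$ to a compact codimension zero submanifold near which $\alpha$ is still a
contact sphere. Remove one point from each of the finitely many components of
$M\setminus A$. By Theorem~\ref{thm:gromov}~(i), on the punctured manifold $\alpha$ is
homotopic to a contact sphere, relative to a neighbourhood of~$A$.

Let $B\subset M\setminus A$ be a small ball around one of the punctures, and $G'$ the
germ along~$\partial B$. Let $G$ be the germ of $\omega$ along the unit sphere
in~$\R^3$. Both spheres are cooriented outwards. By Proposition~\ref{prop:germs}, we
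can attach a shell $[0,1]\times S^2$ to the unit ball so as to obtain a contact sphere
on a ball with boundary germ~$G'$. Since every diffeomorphism of $S^2$ extends over
the ball, this gives a contact sphere on $B$ that matches the one outside.
Doing this at each puncture proves the theorem.
\end{proof}

\section{Homotopy classes}
Let $M$ be closed and connected. The group $\pi_3(\SO(3))\cong\Z$ acts freely and
transitively, by modification in a ball, on the homotopy classes of coframes that
induce a given spin structure. So we may identify this set of classes with~$\Z$.

\begin{prop}
\label{prop:degree}
For each spin structure on~$M$, the set of homotopy classes that contain a contact
sphere includes a half-line in~$\Z$.
\end{prop}

\begin{proof}
We first compare the standard contact sphere $\alpha^0$ on $S^3$ with the contact sphere
$\alpha^1$ obtained in Example~\ref{ex:lens} for $k=2$. Perform that surgery along
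$\{z_2=0\}$, whose direction is $\lambda=(1,0,0)$, using the coordinates
$\varphi=\arg z_1$ and $z=\rme^{\rmi\varphi}z_2$, and cut-off functions of $r=|z|$.
Then $\alpha^1_\lambda$ is of the form $f(r)\,\rmd\varphi+g(r)\,\rmd\theta$ between the two
core circles. Its kernel cuts out a linear foliation on each torus $\{r=\text{const.}\}$,
whose slope we measure like a surgery coefficient. Starting at $\{z_1=0\}$, this slope
decreases from $0$ to~$-\infty$, and then from $+\infty$ to $-1/2$. In a basis formed by
the two meridians, the foliation turns through an angle $3\pi/2$, as against $\pi/2$ for
the standard structure. So $\ker\alpha^1_\lambda$ results from the standard contact
structure by a simple Lutz twist along a Hopf fibre, which changes the Hopf invariant
by~$\pm1$, see \cite[Section~4.3]{geig08}. Since $\pi_3(\SO(3))\rightarrow\pi_3(S^2)$ is
an isomorphism, the classes of $\alpha^0$ and $\alpha^1$ differ by~$\pm1$.

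The connected sum with $\alpha^0$ or $\alpha^1$, as in Lemma~\ref{lem:handle}, modifies
a contact sphere on $M$ inside a model ball. The homotopy class of the coframe on the
neck is fixed by the condition $b>0$. So these two operations change the class of the
contact sphere by two fixed, consecutive integers. The combinations of two consecutive
integers with non-negative integer coefficients include a half-line, and the claim follows from
Corollary~\ref{cor:existence}.
\end{proof}

\begin{rem}
Our construction gives no control over the relative degree of the contact spheres that
fill the holes in Theorem~\ref{thm:extension}. Whether every homotopy class of coframes
contains a contact sphere remains open, even on~$S^3$.
\end{rem}

\end{document}
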